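\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\dbar{\overline\partial}
\def\hs{\hat\sigma}
\def\hO{\hat\Omega}
\def\hD{\hat D}
\def\cH{\mathcal H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Degenerate anisotropic inverse problem]{On the inverse problem for degenerate anisotropic conductivity in arbitrary plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\hO\subset\R^2$ be a bounded domain, possibly of infinite connectivity, and $\Gamma$ a Lipschitz piece of its boundary. Let $\hs$ be a measurable anisotropic conductivity which is locally elliptic in $\hO\cup\Gamma$ and may degenerate in any way at the rest of the boundary. From measurements on $\Gamma$ we construct a domain $\Omega$, an isotropic conductivity $\sigma$, and the values on $\Gamma$ of a locally quasiconformal embedding $F:\hO\to\Omega$ which carries $\hs$ to $\sigma$ and omits only a removable set. This gives a necessary and sufficient condition for two such media to have the same data. In particular, every locally elliptic cloak in the plane comes from a change of variables.
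\end{abstract}

\maketitle

\section{Introduction}
Let $\hO\subset\R^2\sim\C$ be a bounded domain. Let $\Gamma$ be a non-empty open subset of $\partial\hO$, near each point of which $\hO$ is the region on one side of a Lipschitz graph. Nothing is assumed about $\partial\hO\setminus\Gamma$. A conductivity is a measurable field $\hs$ of positive definite symmetric matrices. We call it \emph{locally elliptic} in $\hO\cup\Gamma$ if $\hs$ and $\hs^{-1}$ are essentially bounded on each compact subset of $\hO\cup\Gamma$. The power needed to maintain a voltage $f$ on $\Gamma$, the rest of the boundary being insulated, is
\begin{equation}\label{data}
Q_{\hs}(f)=\inf\Big\{\int_{\hO}\hs\nabla u\cdot\nabla u\;:\;u|_\Gamma=f\Big\},
\end{equation}
where $u$ runs over the functions of finite energy in $H^1_{loc}(\hO)$. If the rest of the boundary is grounded, we also require $u$ to vanish outside a compact subset of $\hO\cup\Gamma$, and we write $Q^0_{\hs}(f)$. For $\Gamma=\partial\hO$ both are the quadratic form of the Dirichlet-to-Neumann operator. The inverse problem, which goes back to Calder\'on \cite{C}, asks what these data say about $\hO$ and $\hs$.

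There are two obstructions to uniqueness. The first is a change of variables: a locally quasiconformal homeomorphism $\Phi$ which fixes $\Gamma$ transforms $\hs$ into the conductivity
$$\Phi_*\hs=\Big(\frac{D\Phi\,\hs\;{}^tD\Phi}{\det D\Phi}\Big)\circ\Phi^{-1},$$
which has the same data. The second is the deletion of a small set. A relatively closed subset $E$ of a domain $\Omega$ is called \emph{removable} if it has zero area and every $u\in H^1_{loc}(\Omega\setminus E)$ with $|\nabla u|\in L^2_{loc}(\Omega)$ belongs to $H^1_{loc}(\Omega)$. This property is local and quasiconformally invariant. For compact sets it describes the null sets $N_{\mathfrak D}$ of Ahlfors and Beurling \cite{AB}. Deleting a removable set away from $\Gamma$ does not change $Q_{\hs}$, and deleting a set of zero capacity does not change $Q^0_{\hs}$. By combining the two operations one can blow up a point into an invisible hole. This is the origin of the counterexamples and cloaks of \cite{LTU}, \cite{GLU}, \cite{KSVW}.

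The positive results exclude such examples by global bounds. For smooth conductivities, uniqueness up to a change of variables follows from Sylvester \cite{S} and Nachman \cite{N}. For uniformly elliptic measurable ones in simply connected domains it is due to Astala, Lassas and P\"aiv\"arinta \cite{AP}, \cite{ALP}. Some degeneracy is allowed in \cite{ALP2}, under conditions of exponential integrability, and in \cite{NRT}, for scalar $\sigma$ with $\log\sigma\in\dot H^1$. Local data are treated in \cite{IUY} for smooth coefficients. Recently Harrach \cite{H} proved that a uniformly elliptic scalar conductivity on a known, arbitrary domain is determined by either kind of local data, under a weaker condition on $\Gamma$ than ours.

Our starting point is the theorem of Henkin and Santacesaria \cite{HS}. They take a $C^1$ domain of any finite connectivity and a $C^2$ conductivity, isotropic near the boundary. From data on the whole boundary they reconstruct an isotropic model $(\Omega,\sigma)$ and the boundary values of the map onto it. The purpose of this article is to prove the following.

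\begin{theo}\label{teo1}
Let $\hO$ and $\Gamma$ be as above and let $\hs$ be locally elliptic in $\hO\cup\Gamma$. Suppose that $Q_{\hs}$ is known, and that $\hO$ is known near $\Gamma$.

Then one can reconstruct a domain $\Omega\subset\C$, an isotropic conductivity $\sigma$ locally elliptic in $\Omega$, and the boundary values $F|_\Gamma$ of a locally quasiconformal homeomorphism $F:\hO\to\Omega\setminus E$, where $E$ is removable and $F_*\hs=\sigma$.

The set $E$ is empty if the ratio of the eigenvalues of $\hs$ is bounded and no component of $\partial\hO$ is a point.
\end{theo}

What is new here is that there is no bound or integrability condition on $\hs$ or $\hs^{-1}$, and no regularity or finiteness condition on the unknown domain. The counterexamples above therefore lie inside the class considered, and we can show that there are no others.

\begin{theo}\label{teo2}
Let $(\hO_j,\hs_j)$, $j=1,2$, be as in Theorem \ref{teo1}, with the same $\Gamma$ and with $\hO_1=\hO_2$ near $\Gamma$. Then $Q_{\hs_1}=Q_{\hs_2}$ if and only if there are removable sets $E_j\subset\hO_j$, not accumulating at $\Gamma$, and a locally quasiconformal homeomorphism
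$$\Phi:\hO_1\setminus E_1\to\hO_2\setminus E_2$$
which extends homeomorphically by the identity on $\Gamma$ and satisfies $\Phi_*\hs_1=\hs_2$.

Likewise, $Q^0_{\hs_1}=Q^0_{\hs_2}$ if and only if the same holds with sets $E_j$ of zero capacity.
\end{theo}

\begin{cor}\label{cor}
\textup{(a)} If in Theorem \ref{teo2} both conductivities are isotropic and either kind of data agree, then $\hO_1\setminus E_1=\hO_2\setminus E_2$ and $\hs_1=\hs_2$ almost everywhere.

\textup{(b)} Let $\Gamma$ be the unit circle and $\hO$ a subdomain of the unit disc $\D$. Then $Q_{\hs}$ equals the data of the homogeneous disc if and only if $\hs=\Phi_*I$ for a compact removable set $E\subset\D$ and a locally quasiconformal homeomorphism $\Phi:\D\setminus E\to\hO$ fixing $\Gamma$.
\end{cor}

As in \cite{HS}, we follow the scheme of Novikov \cite{No} and Nachman \cite{N}. A boundary integral equation gives the scattering amplitude $q(\lambda)$, and the Faddeev-type solutions $\psi^\pm(z,\lambda)$ satisfy a $\dbar$-equation in $\lambda$ with coefficient $\pm q$. In \cite{HS} and \cite{ALP} the isothermal coordinate is the limit of $\lambda^{-1}\log\psi$ as $\lambda\to\infty$, and this asymptotic behaviour singles out $\psi$. No such limit is available in our setting.

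Our main tool replaces it. It is a Liouville theorem: among the solutions of the $\dbar$-equation which have a logarithm of linear growth, $\psi^+(z,\cdot)$ is determined by the values of its logarithm at $\lambda=0$ and $\lambda=1$. It follows that $\psi^\pm$ are limits of solutions of linear Fredholm equations. We then take the largest region on which these limits define an elliptic conductivity, and prove that it exceeds the true domain by a removable set. The steps are
$$Q_{\hs}\to\psi^\pm|_{\Gamma}\to q(\lambda)\to\psi^\pm\to\left\{\begin{array}{c}\sigma\\ \Omega\\ F|_\Gamma\end{array}\right.$$
The Beltrami form of the Faddeev-type solutions, and the idea of counting zeros of differences of their logarithms in the variable $\lambda$, come from \cite{AP}. They are also used in \cite{H}.

\begin{rem}
Some hypothesis of local ellipticity is needed. A scalar conductivity which vanishes like the distance to a smooth closed curve insulates the region inside the curve, and this region has no effect on the data.
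\end{rem}

\begin{rem}
We obtain no rate of convergence and no stability estimate. For grounded data we prove the classification but give no reconstruction formula. Planarity is essential in our proof, and surfaces of positive genus are not treated.
\end{rem}

\section{Reduction to a circle}\label{secred}

Let $J$ be the rotation by $\pi/2$. A function $f=U+iV\in H^1_{loc}$ is called \emph{$\sigma$-holomorphic} if $\nabla V=J\sigma\nabla U$. These functions form a real vector space which contains the complex constants. Where $\sigma$ is uniformly elliptic they are quasiregular, with distortion controlled by the ellipticity bounds.

We use the following standard facts (see \cite{AIM}). A non-constant quasiregular map is continuous, open and discrete, has positive local index, and maps null sets to null sets. A bounded family of $K$-quasiregular maps is normal and is bounded in $H^1_{loc}$. A locally quasiconformal change of variables preserves $H^1_{loc}$, the energy and $\sigma$-holomorphy, provided $\sigma$ is pushed forward. Finally, the local homeomorphic solutions of
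\begin{equation}\label{belt}
\partial_{\bar z}G=\frac{\sigma^{22}-\sigma^{11}-2i\sigma^{12}}{\sigma^{11}+\sigma^{22}+2\sqrt{\det\sigma}}\;\partial_zG
\end{equation}
are the charts of a complex structure, and $G_*\sigma=(\det\sigma)^{1/2}\circ G^{-1}\,I$ (\cite{S}, \cite{ALP}). We call them isothermal charts.

Cover $\Gamma$ by open rectangles in which $\hO$ is a Lipschitz subgraph and which meet $\partial\hO$ only in $\Gamma$. Let $W$ be the part of their union outside the closure of $\hO$. Put
$$\hD=\hO\cup\Gamma\cup W,\qquad \hs=I\ \text{ on }W.$$
Then $\hD$ is a domain and $\hs$ is locally elliptic in it. Apply a M\"obius transformation which sends a closed disc in $W$ onto $\{|z|\ge1/4\}\cup\{\infty\}$, discard the point $\infty$, and keep the same notation. In particular,
\begin{equation}\label{norm}
\hD\supset\{|z|\ge1/4\},\qquad \hs=I\ \text{ for }|z|\ge1/2 .
\end{equation}

Let $\T=\partial\D$. For real $g\in H^{1/2}(\T)$, let $u_g$ minimize the energy $\int_{\hD\cap\D}\hs\nabla u\cdot\nabla u$ among the functions of $H^1_{loc}(\hD\cap\D)$ with trace $g$ on $\T$. Since $\hD\cap\D$ is connected, the parallelogram law and the Poincar\'e inequality show that $u_g$ exists, is unique, and is the limit in $H^1_{loc}$ of every minimizing sequence. The minimum is the quadratic form of a symmetric operator $\Lambda:H^{1/2}(\T)\to H^{-1/2}(\T)$.

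Minimizing first over $\hO$, we find
\begin{equation}\label{glue}
\langle\Lambda g,g\rangle=\min\Big\{\int_{W\cap\D}|\nabla u|^2+Q_{\hs}(u|_\Gamma)\;:\;u|_\T=g\Big\},
\end{equation}
and the minimizer is the restriction of $u_g$ to $W\cap\D$. So $\Lambda$ and these restrictions are known from the data.

\begin{lem}\label{approx}
There are conductivities $\sigma_n$ on $\C$, each uniformly elliptic and equal to $I$ for $|z|\ge1/2$, with the following properties. On every compact subset of $\hD$ we have $\sigma_n=\hs$ for large $n$. The Dirichlet-to-Neumann operators $\Lambda_n$ of $\sigma_n$ on $\D$ are uniformly bounded and converge weakly to $\Lambda$.
\end{lem}

\begin{proof}
Exhaust $\hD$ by increasing smoothly bounded domains $D_n\supset\{|z|\ge1/4\}$ with $\overline{D_n}\subset\hD$. Let $Q_n(g)$ be the minimal energy in $D_n\cap\D$ with trace $g$ on $\T$. Then $Q_n(g)$ increases and is at most $\langle\Lambda g,g\rangle$. A weak limit of the minimizers in $H^1_{loc}$ has energy at most $\lim Q_n(g)$, so $Q_n(g)\to\langle\Lambda g,g\rangle$.

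The $n$-th minimizer extends to $\D$ with $H^1$ norm at most $C_n\|g\|_{H^{1/2}}$. Put $\sigma_n=\hs$ on $D_n$ and $\sigma_n=(nC_n^2)^{-1}I$ elsewhere. Then
$$Q_n(g)\le\langle\Lambda_ng,g\rangle\le Q_n(g)+n^{-1}\|g\|_{H^{1/2}}^2,$$
and we conclude by polarization.
\end{proof}

Up to and including Proposition \ref{remov}, we use only that $\hD$ is a plane domain, that $\hs$ is locally elliptic in it, and that (\ref{norm}) holds.

\section{An integral equation and Faddeev-type solutions}

Let $\cH g$ be the primitive of $\Lambda g$ on $\T$ with mean zero, and let $\cH_0$ be the same operator for the homogeneous disc. Let $\Pi$ be the projection onto the closed span of $z^{-1},z^{-2},\dots$. The following equation is a variant of the one in \cite{AP2}.

\begin{prop}\label{bie}
For all $\lambda,c\in\C$ the real-linear Fredholm equation
\begin{equation}\label{bord}
m=c+i\,\Pi\big[e^{-\lambda z}(\cH-\cH_0)\re(e^{\lambda z}m)\big]
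\end{equation}
has a unique solution $m=m_c(\cdot,\lambda)\in H^{1/2}(\T)$. It is real-analytic in $\lambda$.
\end{prop}

\begin{proof}
The difference between $u_g$ and the harmonic extension of $g$ is harmonic in $1/2<|z|<1$ and vanishes on $\T$. Hence $\cH-\cH_0$ is smoothing and the equation is of Fredholm type.

Suppose that $m-c$ is in the range of $\Pi$, and write $e^{\lambda z}m=U+iV$. Then (\ref{bord}) says that $\Pi(e^{-\lambda z}\rho)=0$, where $\rho=(U+i\cH_0U)+i(V-\cH U)$. This is equivalent to $\Pi\rho=0$, and therefore to
\begin{equation}\label{conj}
V-\cH U=\text{const}.
\end{equation}

Let now $c=0$ and $m\ne0$. Let $f_n$ be $\sigma_n$-holomorphic in $\D$, with real part $U$ on $\T$ and with imaginary part of the same mean as $V$. These functions are bounded in $H^1$ of the annulus $1/2<|z|<1$. By Lemma \ref{approx} and (\ref{conj}), they converge there to a holomorphic function with trace $U+iV$. So $m$ extends holomorphically to $|z|>1/2$, and it vanishes at $\infty$. On a circle $|z|=r\in(1/2,1)$ free of zeros, $e^{\lambda z}m$ has winding number at most $-1$. But the $f_n$ are quasiregular in $\D$ and have non-negative winding numbers. This contradiction proves uniqueness, hence existence. The operator is real-analytic in $\lambda$, and so is its inverse.
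\end{proof}

We have $m_c=c+(\alpha c+\beta\bar c)z^{-1}+O(z^{-2})$, with $\alpha,\beta$ depending on $\lambda$. We define the \emph{scattering amplitude} by $q=\bar\beta$, that is
\begin{equation}\label{scatt}
\overline{q(\lambda)}=\frac1{4\pi i}\int_\T\big(m_1(z,\lambda)+i\,m_i(z,\lambda)\big)\,dz .
\end{equation}
The amplitude $b(\lambda)$ of \cite{HS} corresponds to $4\pi\bar\lambda q(\lambda)$. For uniformly elliptic conductivities the next statement is essentially contained in \cite{AP}. What matters for us is that its constants are absolute.

\begin{prop}\label{fadd}
The function $e^{\lambda z}m_c$ extends from $|z|\ge1$ to a $\hs$-holomorphic function $f_c(\cdot,\lambda)$ on $\hD$, real-linear in $c$. Define $\psi^\pm$ by
$$f_c=\re(c\psi^+)+i\im(c\psi^-).$$
Then $|q|\le1/2$ and the following hold.
\begin{itemize}
\item[(a)] For $|c|=1$ we have $f_c=ce^{Z_c}$, where $Z_c=\lambda z+O(1/z)$ at infinity and
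$$|Z_c-\lambda z|\le2|\lambda|,\qquad|\im(Z_c-Z_1)|\le\pi .$$
For $\lambda\neq0$ the map $Z_c(\cdot,\lambda)$ is injective.
\item[(b)] $\psi^\pm=\exp\gamma^\pm$, where $\gamma^\pm$ is continuous on $\hD\times\C$, $\gamma^\pm(z,0)=0$, and $\gamma=\gamma^\pm(z,\cdot)$ solves
\begin{equation}\label{dbar}
\partial_{\bar\lambda}\gamma=\pm q\,e^{\bar\gamma-\gamma}.
\end{equation}
\item[(c)] For every $a\in\C$, $|\gamma^\pm-a|\le2\max_{|c|=1}|Z_c-a|+2$. In particular
\begin{equation}\label{type}
|\gamma^\pm(z,\lambda)-\lambda z|\le4|\lambda|+2 .
\end{equation}
\item[(d)] In $\hD\cap\D$ we have $\re f_c=u_g$, with $g=\re f_c|_\T$.
\end{itemize}
\end{prop}

\begin{proof}
We first treat one of the conductivities $\sigma_n$, on the whole plane. Proposition \ref{bie} applies to it. By (\ref{conj}) there is exactly one $\sigma_n$-holomorphic function $f_c=e^{\lambda z}(c+O(1/z))$, and it depends smoothly on $\lambda$.

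For $c\ne0$ its winding number on large circles is $0$, so it has no zeros. This defines $Z_c$, which is jointly continuous and vanishes for $\lambda=0$. For $\lambda\ne0$ the map $Z_c/\lambda$ is quasiregular of degree one, hence a homeomorphism of $\C$. It is conformal for $|z|>1/2$, so by Koebe's theorem it maps $\{|z|\le1/2\}$ into $\overline\D$. With the maximum principle this gives $|Z_c-\lambda z|\le2|\lambda|$.

If $c$ is not real, no non-trivial real combination of $f_c$ and $f_1$ has a zero. So $f_c/f_1$ is never real, and $|\im(Z_c-Z_1)|\le\pi$. For $|z|>1/2$ write $f_c=cA+\bar cB$ with $A,B$ holomorphic. The absence of zeros gives $|B|<|A|$. Since $B/A=\beta/z+O(z^{-2})$, the Schwarz lemma gives $|q|\le1/2$.

With $\lambda=\lambda_1+i\lambda_2$, the function $\partial_{\lambda_1}f_c+\partial_{\lambda_2}f_{ic}$ is $\sigma_n$-holomorphic and equals $e^{\lambda z}(2\beta\bar c+O(1/z))$ at infinity. It is therefore $f_{2\beta\bar c}$. Real and imaginary parts give $\partial_{\bar\lambda}\psi^\pm=\pm q\overline{\psi^\pm}$. The map $c\mapsto f_c(z,\lambda)$ is invertible, so $\psi^\pm\ne0$. Moreover $\psi^\pm(z,0)=1$. This proves (b).

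Fix $z$ and let $c=c(\lambda)$ be the unit number for which $f_c(z,\lambda)>0$. Then $f_c\le|\psi^+|\le\max_{|c'|=1}|f_{c'}|$, so $\re\gamma^+$ lies between the extreme values of $\re Z_{c'}$. Also $\re(c\psi^+)>0$ and $ce^{Z_c}>0$, so $|\im(\gamma^+-Z_c)|<\pi/2$ by continuity from $\lambda=0$. This gives (c) for $\gamma^+$. For $\gamma^-$ choose $c$ with $-if_c(z,\lambda)>0$.

Now fix $\lambda$ and $c$, and let $n\to\infty$. The functions $Z^n_c$ attached to $\sigma_n$ are bounded and, for large $n$, uniformly quasiregular on compact subsets of $\hD$. So they form a normal family. For any limit $Z_c$, the function $ce^{Z_c}$ is $\hs$-holomorphic, has the form $e^{\lambda z}(c+O(1/z))$, and satisfies (\ref{conj}) on $\T$. It thus equals $e^{\lambda z}m_c$ for $|z|\ge1$. Two $\hs$-holomorphic functions which agree on an open set agree on $\hD$. Hence the whole sequence converges, and $q_n\to q$ pointwise.

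The functions $\gamma_n^\pm$ are locally bounded and have bounded $\bar\lambda$-derivatives, so they are equicontinuous in $\lambda$, locally uniformly in $z$. Therefore (a), (b), (c) pass to the limit; injectivity does so by Hurwitz's theorem. Finally, by lower semicontinuity and Lemma \ref{approx}, the energy of $\re f_c$ in $\hD\cap\D$ is at most $\langle\Lambda g,g\rangle$. This is (d).
\end{proof}

\section{A Liouville theorem for the $\dbar$-equation}

Solutions of (\ref{dbar}) are understood to be continuous. They belong to $W^{1,p}_{loc}$ for all $p<\infty$.

\begin{lem}\label{pos}
Let $\gamma_1,\gamma_2$ solve (\ref{dbar}) in a disc, with the same sign, and let $a\in\R+i\pi\Z$. Then either $\gamma_1-\gamma_2-a$ vanishes identically, or its zeros are isolated and have positive index.
\end{lem}

\begin{proof}
The function $Y=\gamma_1-\gamma_2-a$ satisfies $|\partial_{\bar\lambda}Y|\le2|q|\,|\im Y|\le|Y|$. By the similarity principle \cite{V}, it is locally the product of a holomorphic function and a continuous function without zeros.
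\end{proof}

Give $\hD$ the complex structure of the isothermal charts. Let $\Sigma$ be the set of injective holomorphic functions on $\hD$ of the form $z+O(1/z)$ at infinity. By Koebe's theorem they are bounded by $1$ on $\hD\cap\{|z|\le1/2\}$, and $\Sigma$ is compact for locally uniform convergence.

\begin{lem}\label{scal}
We have $\gamma^\pm=Z_1+o(|\lambda|)$ as $\lambda\to\infty$, locally uniformly in $\hD$. Every sequence $R_j\to\infty$ has a subsequence along which $R_j^{-1}\gamma^\pm(z,R_j\lambda)$ converge locally uniformly on $\hD\times\C$ to a common limit $L$, and
\begin{equation}\label{univ}
\frac{L(\cdot,\lambda)-L(\cdot,\lambda')}{\lambda-\lambda'}\in\Sigma\qquad\text{for all }\lambda\ne\lambda'.
\end{equation}
\end{lem}

\begin{proof}
Let $|c_j|=1$ and $|\lambda_j|\le CR_j$. The functions $R_j^{-1}Z_{c_j}(\cdot,\lambda_j)$ form a normal family. We claim that every limit $h$ is holomorphic. This is a local form of the growth estimate of \cite{AP}; compare \cite[Lemma 4]{H}.

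Work on a relatively compact disc $B$ of an isothermal chart, where the conductivity is $e^{2s}$ with $s$ bounded. Let $t$ be real and smooth on $\overline B$, with $|t|\le\|s\|_\infty$. For $f_{c_j}(\cdot,\lambda_j)=U+iV$ put $X_j=e^tU+ie^{-t}V$. From $V_{\bar z}=ie^{2s}U_{\bar z}$ we get
$$\partial_{\bar z}X_j-t_{\bar z}\overline{X_j}=\tanh(t-s)\,\big(\partial_{\bar z}\overline{X_j}-t_{\bar z}X_j\big).$$
There is a logarithm $Y_j$ of $X_j$ with $|Y_j-Z_{c_j}|\le C$ and $|\nabla Y_j|\le C(|\nabla Z_{c_j}|+|\nabla t|)$. The identity gives
$$|\partial_{\bar z}Y_j|\le|t-s|\,|\partial_zY_j|+|\nabla t| .$$
Since $\|\nabla Z_{c_j}\|_{L^2(B)}\le CR_j$, it follows that
$$\limsup_j R_j^{-1}\|\partial_{\bar z}Y_j\|_{L^1(B)}\le C\|t-s\|_{L^2(B)},$$
with $C$ independent of $t$. As $Y_j/R_j\to h$ and the right side can be made arbitrarily small, the claim follows.

Take $R_j=|\lambda_j|$. By Proposition \ref{fadd}(a), any limit of $(Z_{c_j}-Z_1)/R_j$ is real-valued and vanishes at infinity. Being holomorphic, it is zero. So $\max_c|Z_c-Z_1|=o(|\lambda|)$, and Proposition \ref{fadd}(c) gives the first assertion.

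The functions $R^{-1}\gamma^\pm(z,R\lambda)$ are equicontinuous in $\lambda$, and the functions $R^{-1}Z_1(z,R\lambda)$ are equicontinuous in $z$. Their differences tend to zero locally uniformly. Hence $L$ exists along a subsequence. It is holomorphic in $z$ and equals $\lambda z+O(1/z)$.

It remains to prove injectivity in (\ref{univ}). For $a\in\R+i\pi\Z$ consider, on $\C$,
$$Y=Z^n_1(\cdot,R\lambda)-Z_1^n(\cdot,R\lambda')-a .$$
A zero of $Y$ is a zero, of the same index, of $f^n_1(\cdot,R\lambda)-e^af_1^n(\cdot,R\lambda')$. This function is $\sigma_n$-holomorphic because $e^a$ is real, so the index is positive. Since $Y\sim R(\lambda-\lambda')z$ at infinity, the sum of the indices is $1$.

Suppose that the non-constant holomorphic function $L(\cdot,\lambda)-L(\cdot,\lambda')$ took a value $v$ at two points. It would then have positive winding number about $v$ on two small disjoint circles. Take $R=R_j$ large, $|a-Rv|\le\pi$, and then $n$ large. Then $Y$ has a zero inside each circle, which is impossible.
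\end{proof}

\begin{prop}\label{liou}
Fix a sign. Let $\gamma$ solve (\ref{dbar}) in $\C$, with $\gamma(0)=0$ and $|\gamma(\lambda)|\le C(1+|\lambda|)$. Suppose that for some $z_*\in\hD$ one of the following holds:
\begin{itemize}
\item[(a)] $\gamma(1)=\gamma^\pm(z_*,1)$;
\item[(b)] $\im\big(\gamma(\lambda)-\gamma^\pm(z_*,\lambda)\big)=o(|\lambda|)$ as $\lambda\to\infty$.
\end{itemize}
Then $\gamma=\gamma^\pm(z_*,\cdot)$.
\end{prop}

\begin{proof}
Put $Y_z=\gamma-\gamma^\pm(z,\cdot)$. Choose $R_j\to\infty$ as in Lemma \ref{scal}, and such that $R_j^{-1}\gamma(R_j\lambda)$ converges locally uniformly to a function $\ell$. Then
$$R_j^{-1}Y_z(R_j\lambda)\to\varphi_z(\lambda):=\ell(\lambda)-L(z,\lambda).$$
We have $\varphi_z(0)=0$. Both $\ell$ and $L(z,\cdot)$ have $\bar\lambda$-derivative bounded by $1/2$. So they lie in $W^{1,p}_{loc}$ for all $p<\infty$ and are differentiable almost everywhere.

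\emph{Step 1: the Jacobian of $\varphi_z$ is non-negative wherever $\varphi_z$ is differentiable.}
Otherwise $\varphi_z-\varphi_z(\lambda_0)$ has winding number $-1$ on a small circle $S$ around some $\lambda_0$. Choose $a_j\in\R+i\pi\Z$ within distance $\pi$ of $R_j\varphi_z(\lambda_0)$. For large $j$ the function $Y_z-a_j$ has winding number $-1$ on $R_jS$. This contradicts Lemma \ref{pos}.

\emph{Step 2: each $\varphi_z$ is quasiregular on $\C$, or zero.}
For almost every $\lambda$, the function $\ell$ and the functions $L(z',\cdot)$, with $z'$ in a countable dense set, are differentiable at $\lambda$. By (\ref{univ}) and the compactness of $\Sigma$, the same then holds for all $z'\in\hD$. Fix such a $\lambda$ and put $P=\partial_\lambda L(\cdot,\lambda)$ and $H=\partial_{\bar\lambda}L(\cdot,\lambda)$. Letting $\lambda'\to\lambda$ along rays in (\ref{univ}), we find
\begin{equation}\label{pair}
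P+e^{i\theta}H\in\Sigma\qquad\text{for all }\theta\in\R .
\end{equation}
Thus $|dH|\ne|dP|$ at every point. Since $|dH|<|dP|$ near infinity, this inequality holds throughout $\hD$.

The pairs $(P,H)$ which satisfy (\ref{pair}) form a compact set. So there are $r\in(0,1)$ and $k<1$, depending on $z$ but not on $\lambda$, with the following property: the branch of $P^{-1}$ through $z$ is defined on the closed disc of centre $P(z)$ and radius $r$, and $H\circ P^{-1}$ is $k$-Lipschitz there.

Put $p=|\partial_\lambda\varphi_z|=|\partial_\lambda\ell-P(z)|$ and $t=\min(r,p)$. Using this branch, choose $z'$ so that $P(z')$ lies on the segment from $P(z)$ to $\partial_\lambda\ell$, at distance $t$ from $P(z)$. By Step 1, $|\partial_{\bar\lambda}\varphi_{z'}|\le|\partial_\lambda\varphi_{z'}|=p-t$. Hence
$$|\partial_{\bar\lambda}\varphi_z|\le p-t+|H(z')-H(z)|\le p-(1-k)\min(r,p).$$
For $p\le2$ the right side is at most $(1-(1-k)r/2)\,p$. For $p\ge2$ we have $|\partial_{\bar\lambda}\varphi_z|\le1\le p/2$. This proves Step 2.

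\emph{Step 3: if $\varphi_{z_0}\equiv0$, then for every $z\ne z_0$ the only zero of $Y_z$ is $\lambda=0$, with index one.}
Indeed, $\varphi_z=L(z_0,\cdot)-L(z,\cdot)$ is injective by (\ref{univ}). So its winding number on the unit circle is $\pm1$. The same holds for $Y_z$ on $|\lambda|=R_j$ for all large $j$, and Lemma \ref{pos} applies.

\emph{Step 4: case} (a).
Let $A$ be the set of $z\in\hD$ such that either $Y_z\equiv0$, or the only zero of $Y_z$ is $\lambda=0$, with index one. We show that $A=\hD$.

If $|z|$ is large, then by (\ref{type}) the term $-\lambda z$ dominates $Y_z$ on large circles. So $z\in A$.

If $z\notin A$, then $Y_z$ has winding number at least $2$ on some circle. This persists for nearby $z$, so $A$ is closed.

Let $z_0\in A$. If $\varphi_{z_0}\equiv0$, then $A=\hD$ by Step 3. Otherwise, by Step 2, $\varphi_{z_0}$ has no zeros on some circle $|\lambda|=\rho$. For $z$ near $z_0$ we have $|\varphi_z-\varphi_{z_0}|<|\varphi_{z_0}|$ on this circle. So for all large $j$, the winding number of $Y_z$ on $|\lambda|=\rho R_j$ equals that of $Y_{z_0}$, which is $1$. Hence $z\in A$, and $A$ is open.

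As $\hD$ is connected, $A=\hD$. Under (a) the function $Y_{z_*}$ vanishes at $0$ and at $1$, so it vanishes identically.

\emph{Step 5: case} (b).
Now $\varphi_{z_*}$ is real-valued, so it is zero by Step 2. By Step 3, $Y_z(\lambda)\ne0$ whenever $z\ne z_*$ and $\lambda\ne0$. Therefore the winding number of $z\mapsto Y_z(\lambda)$ along a small circle around $z_*$ is the same for all $\lambda\ne0$. For $\lambda=R_j$ large it equals that of $L(z_*,1)-L(z,1)$, which is not zero by (\ref{univ}). So for each $\lambda\neq0$ the function $z\mapsto Y_z(\lambda)$ has a zero inside the circle, and this zero can only be $z_*$.
\end{proof}

Define
\begin{equation}\label{iota}
\iota(z)=\gamma^+(z,1),\qquad z\in\hD .
\end{equation}
If $\iota(z)=\iota(z')$, Proposition \ref{liou}(a) gives $\gamma^+(z,\cdot)=\gamma^+(z',\cdot)$, and then $z=z'$ by (\ref{univ}). By invariance of domain, $\iota$ is a homeomorphism of $\hD$ onto a plane domain. We shall reconstruct the medium in the coordinate $\zeta=\iota(z)$.

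\section{The truncated $\dbar$-equation and the reconstruction of $\sigma$}

We cut off $q$ at $|\lambda|=R\ge1$, as is done in the numerical $\dbar$-method (\cite{KLMS}, \cite{LPS}), and we normalize the solutions at $\lambda=0$. For $w\in\C$ consider
\begin{equation}\label{trunc}
\mu^\pm_R(w,\lambda)=1\pm\frac1\pi\int_{|l|<R}\Big(\frac1{\lambda-l}+\frac1l\Big)q(l)\,e^{\bar l\bar w-lw}\,\overline{\mu_R^\pm(w,l)}\;dA(l).
\end{equation}

\begin{prop}\label{conv}
Equation (\ref{trunc}) has a unique continuous solution, and this solution has no zeros. Put $\gamma_R^\pm=\lambda w+\log\mu_R^\pm$, with $\gamma_R^\pm(w,0)=0$. For each $\zeta\in\C$ there is exactly one point $w_R(\zeta)$ such that $\gamma_R^+(w_R(\zeta),1)=\zeta$. If $\zeta=\iota(z)$ with $z\in\hD$, then
\begin{equation}\label{lim}
\lim_{R\to\infty}\gamma_R^\pm(w_R(\zeta),\lambda)=\gamma^\pm(z,\lambda),
\end{equation}
locally uniformly in $\lambda$.
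\end{prop}

\begin{proof}
Let $q_R=q1_{|\lambda|<R}$, and let $\mathcal C$ denote convolution with $1/(\pi\lambda)$. The operator in (\ref{trunc}) is compact on the continuous functions on $|\lambda|\le R$. By the similarity principle and Liouville's theorem, a bounded solution in $\C$ of
$$\partial_{\bar\lambda}\mu=\pm q_R\,e^{\bar\lambda\bar w-\lambda w}\bar\mu$$
is a constant times $\exp\mathcal Cg$, with $|g|\le|q_R|$. So it either vanishes identically or has no zeros. A solution of the homogeneous form of (\ref{trunc}) vanishes at $0$, hence everywhere. This proves the first assertion. Since $|\mathcal Cg|\le R$, we also get
\begin{equation}\label{rough}
|\gamma_R^\pm(w,\lambda)-\lambda w|\le2R .
\end{equation}
The functions $\mu_R^+$ and $i\mu_R^-$ solve the same equation, so no non-trivial real combination of them has a zero. Hence
\begin{equation}\label{phase}
|\im(\gamma_R^+-\gamma_R^-)|<\pi/2 .
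\end{equation}

The map $w\mapsto\gamma_R^+(w,1)$ is continuous, and it is onto by (\ref{rough}) and Brouwer's theorem. The functions $\gamma_R^\pm(w,\cdot)$ solve (\ref{dbar}) with $q_R$ in place of $q$. For $w\ne w'$, the difference $\gamma_R^+(w,\cdot)-\gamma_R^+(w',\cdot)$ has winding number $1$ on large circles. By Lemma \ref{pos} it vanishes only at $\lambda=0$. So $w_R(\zeta)$ is well defined.

Next we improve (\ref{rough}). One of the circles with centre $w$ and radius $9$ or $12$ does not meet $\overline\D$; call it $S$. For $z\in S$ put $Y(z,\lambda)=\gamma^\pm(z,\lambda)-\gamma^\pm_R(w,\lambda)$. By (\ref{type}) and (\ref{rough}),
$$|Y(z,\lambda)-\lambda(z-w)|\le8R<|\lambda(z-w)|\qquad\text{for }|\lambda|=R .$$
By Lemma \ref{pos}, $Y(z,\lambda)\ne0$ for $0<|\lambda|\le R$. So for all these $\lambda$ the winding number of $Y(\cdot,\lambda)$ along $S$ is the same, namely $1$. Thus $\gamma_R^\pm(w,\lambda)$ lies in the convex hull of $\gamma^\pm(S,\lambda)$, and (\ref{type}) gives
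\begin{equation}\label{fine}
|\gamma_R^\pm(w,\lambda)-\lambda w|\le16|\lambda|+2\qquad\text{for }|\lambda|\le R .
\end{equation}

In particular $|w_R(\zeta)-\zeta|\le18$. The functions $\gamma_R^\pm(w_R(\zeta),\cdot)$ are therefore locally bounded, and they have bounded $\bar\lambda$-derivatives. So they are precompact. Any limit pair $(\gamma_\infty^+,\gamma_\infty^-)$ solves (\ref{dbar}) in $\C$, vanishes at $0$ and has linear growth. Since $\gamma^+_\infty(1)=\iota(z)$, Proposition \ref{liou}(a) gives $\gamma_\infty^+=\gamma^+(z,\cdot)$. By (\ref{phase}) and Lemma \ref{scal}, we then have $\im(\gamma_\infty^--\gamma^-(z,\cdot))=o(|\lambda|)$. So $\gamma_\infty^-=\gamma^-(z,\cdot)$ by Proposition \ref{liou}(b).
\end{proof}

For every $\zeta\in\C$ at which the limit exists, define
\begin{equation}\label{theta}
\Theta(\zeta)=\lim_{R\to\infty}\gamma_R^-(w_R(\zeta),1),\qquad
g_c(\zeta)=U_c+iV_c=\re(ce^{\zeta})+i\im\big(ce^{\Theta(\zeta)}\big).
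\end{equation}
These functions are computed from $q$ alone, and $g_c\circ\iota=f_c(\cdot,1)$ on $\hD$.

We call a point of $\C$ \emph{regular} if it has a neighbourhood with the following two properties.
\begin{itemize}
\item[(R1)] $\Theta$ is defined and continuous there, and $g_c$ is injective for every $c\ne0$.
\item[(R2)] In the chart $x+iy=g_1(\zeta)$, the function $g_i$ is $\mathrm{diag}(1,\delta)$-holomorphic, for some positive function $\delta$ with $\delta,1/\delta\in L^\infty$. That is, $g_i\in H^1_{loc}$ and
$$\partial_yV_i=\partial_xU_i,\qquad\partial_xV_i=-\delta\,\partial_yU_i .$$
\end{itemize}
In such a chart all the $g_c$, $c\neq 0$, are $\mathrm{diag}(1,\delta)$-holomorphic. So they are $K$-quasiconformal with one constant $K$.

Every point of $\iota(\hD)$ is regular. Indeed, the $Z_c(\cdot,1)$ are injective and equicontinuous, which gives (R1). In the chart $f_1(\cdot,1)$ the identity map is holomorphic for the push-forward of $\hs$. This symmetric matrix therefore fixes the vector $(1,0)$. So it is $\mathrm{diag}(1,\delta)$, with $\delta$ equal to $\det\hs$ at the corresponding point, and (R2) holds.

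\begin{lem}\label{dens}
Let $B$ be a relatively compact disc in a chart satisfying \textup{(R1)} and \textup{(R2)}, and let $\phi\in C^\infty(\C)$. There are functions $\phi_h$ on $B$, each locally a smooth function of $(V_1,V_i)$, such that $\nabla\phi_h\to\nabla\phi$ weakly in $L^2(B)$ as $h\to0$.
\end{lem}

\begin{proof}
Quasiconformal maps are locally quasisymmetric \cite[Chapter 3]{AIM}. So there is an increasing function $\eta$ with $\eta(0+)=0$, depending only on $K$, such that
$$|g_c(p')-g_c(p)|\le\eta\Big(\frac{|p'-p|}{|p''-p|}\Big)\,|g_c(p'')-g_c(p)|$$
for all $c$, all $p$ near $\overline B$, and all $p',p''\neq p$ within a fixed small distance of $p$. Fix $M>1$ with $\eta(1/M)\le1/6$.

For small $h$ and given $p$, consider the norm $\|c\|=\max_{|p'-p|\le h}|g_c(p')-g_c(p)|$ on $\R^2$. Choose an Auerbach basis $c_1,c_2$, so that $\|c_k\|=1$ and $|a_k|\le\|a_1c_1+a_2c_2\|$ for real $a_1,a_2$. Put
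$$T=\big(V_{c_1}-V_{c_1}(p),\;V_{c_2}-V_{c_2}(p)\big).$$
Then $|T|\le\sqrt2$ on $B(p,h)$.

Let $|p''-p|=Mh$. By (R1) the real-linear map $c\mapsto g_c(p'')-g_c(p)$ is invertible. So it takes the value $i$ at some $c=a_1c_1+a_2c_2$, and $\|c\|\le1/6$ by quasisymmetry. Taking imaginary parts gives $1=a_1T_1(p'')+a_2T_2(p'')$, whence $|T(p'')|\ge3$.

Fix a smooth $\chi:\R^2\to[0,1]$, equal to $1$ on the disc of radius $\sqrt2$ and to $0$ outside the disc of radius $2$. Let $\chi_p=\chi(T)$ on $B(p,Mh)$ and $\chi_p=0$ elsewhere. This is locally a smooth function of $(V_1,V_i)$, and it equals $1$ on $B(p,h)$. The $K$-quasiconformal map $g_{c_k}$ sends $B(p,Mh)$ into a disc of radius $\eta(M)$, so its Dirichlet integral there is bounded. Hence $\int|\nabla\chi_p|^2\le C$, with $C$ independent of $p$ and $h$.

Let $p$ run over the points of $h\Z^2$ within distance $h$ of $B$, and put
$$\phi_h=\sum_p\phi(p)\chi_p\Big/\sum_p\chi_p .$$
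The denominator is at least $1$ on $B$. On each $B\cap B(p,h)$ a bounded number of terms occur, and their coefficients differ from $\phi(p)$ by $O(h)$. So on this set $\phi_h-\phi=O(h)$, and $\phi_h$ has Dirichlet integral $O(h^2)$. There are $O(h^{-2})$ such sets. Thus $\phi_h\to\phi$ uniformly with bounded Dirichlet integrals.
\end{proof}

Since $V_1=y$, we have $\partial_x\phi_h=0$ almost everywhere on the set $\{\partial_xV_i=0\}$. Taking $\phi=x$, we see that this set has zero area. (This non-vanishing is a theorem of Alessandrini and Nesi \cite{AN}.) So the function $\delta$ in (R2) is unique, and
\begin{equation}\label{delta}
\delta=-\frac{\partial_xV_i}{\partial_yU_i}\qquad\text{almost everywhere.}
\end{equation}

Let $D$ be the component of the set of regular points which contains $\iota(\{|z|>1\})$. It contains $\iota(\hD)$. In the charts $g_1$ it carries the locally elliptic conductivity $\mathrm{diag}(1,\delta)$, which equals $\iota_*\hs$ on $\iota(\hD)$. Equation (\ref{belt}) for this conductivity, whose coefficient is $(\sqrt\delta-1)/(\sqrt\delta+1)$, makes $D$ a Riemann surface.

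By Koebe's general uniformization theorem, a Riemann surface homeomorphic to a plane domain is biholomorphic to a plane domain \cite{AS}. Let $G$ be such a biholomorphism for $D$; it is unique up to a conformal map of its image. Put
\begin{equation}\label{final}
\sigma=\sqrt\delta\circ G^{-1},\qquad F=G\circ\iota .
\end{equation}
Then $F$ is a locally quasiconformal embedding of $\hD$ in $G(D)$, and $F_*\hs=\sigma I$.

\section{Reconstruction of the domain}

\begin{prop}\label{remov}
The set $E_0=D\setminus\iota(\hD)$ is removable in $D$.
\end{prop}

\begin{proof}
Identify $\hD$ with $\iota(\hD)$, and let $B\subset D$ be a disc as in Lemma \ref{dens}. Let $\mathcal T$ be the class of bounded functions $u\in H^1_{loc}(B\setminus E_0)$ which have $\nabla u\in L^2$ and vanish outside a compact subset of $B$. They need not vanish near $E_0$.

Extended by zero, such a $u$ has finite energy on $\hD$ and vanishes for large $|z|$. By Proposition \ref{fadd}(d), $U_c$ minimizes the energy in $\hD\cap\D$, and it is harmonic for $|z|>1/2$. Hence
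$$\int_{B\setminus E_0}du\wedge dV_c=\int_{\hD}\hs\nabla U_c\cdot\nabla u=0 .$$

For a smooth function $S$ of $V=(V_1,V_i)$, the symmetry of the second derivatives gives
$$du\wedge dS(V)=d\big(u\,\partial_1S(V)\big)\wedge dV_1+d\big(u\,\partial_2S(V)\big)\wedge dV_i,$$
and $u\,\partial_kS(V)\in\mathcal T$. Splitting $u$ by a smooth partition of unity, we obtain $\int_{B\setminus E_0}du\wedge d\phi_h=0$ for the functions of Lemma \ref{dens}. Let $h\to0$, with $\phi=x$ and with $\phi=y$. This yields
$$\int_{B\setminus E_0}\nabla u=0\qquad\text{for all }u\in\mathcal T .$$

Let $v\in H^1_{loc}(B\setminus E_0)$ be bounded, with $\nabla v\in L^2$. Apply the last identity to $u=v\varphi$, $\varphi\in C_0^\infty(B)$. We find
\begin{equation}\label{weak}
\nabla\big(v1_{B\setminus E_0}\big)=1_{B\setminus E_0}\nabla v\qquad\text{as distributions in }B .
\end{equation}
For $v=1$ this shows that $1_{B\setminus E_0}$ is constant almost everywhere. So $E_0\cap B$ has zero area whenever $B$ meets $\hD$. The set of points near which $E_0$ has zero area is thus open, closed and non-empty, and so it is $D$.

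Now (\ref{weak}) says that $v\in H^1(B)$. The case of unbounded $v$ follows by truncation and the Poincar\'e inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
From $Q_{\hs}$ we compute $\Lambda$ by (\ref{glue}), and $q$ by (\ref{bord}) and (\ref{scatt}). Then (\ref{trunc}), (\ref{theta}), (\ref{delta}) and (\ref{final}) give $D$, $G$ and $\sigma$. By (\ref{glue}) and Proposition \ref{fadd}(d) we know $\psi^+$ on $W\times\C$. This gives $\iota$ and $F$ on $W$, and by continuity on $\Gamma$. Put
$$\Omega=G\big(D\setminus\overline{\iota(W)}\big).$$
This open set contains $F(\hO)$. The difference $E=\Omega\setminus F(\hO)$ equals $\Omega\cap G(E_0)$, which is removable. In particular $F(\hO)$ is dense in $\Omega$, so $\Omega$ is connected.

Suppose now that the ratio of the eigenvalues of $\hs$ is bounded. Then $F^{-1}:\Omega\setminus E\to\hO$ is quasiconformal, and its Dirichlet integral is finite because $\hO$ has finite area. By removability it extends to a quasiregular map $\Psi$ on $\Omega$. This map is open, is injective off $E$, and sends $E$ to a null set. So it is injective, and $\Psi(E)=\partial\hO\cap\Psi(\Omega)$.

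If $E\ne\emptyset$ and no component of $\partial\hO$ is a point, it follows that $E$ contains a continuum $X$ with more than one point. Map the component of $(\C\cup\{\infty\})\setminus X$ containing $\infty$ conformally onto $\D$, and extend this map by zero to the other components. The resulting function has finite Dirichlet integral. By removability and Weyl's lemma it is a bounded non-constant entire function, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2} for insulated data]
Use the same set $W$ for both media. Suppose that $\Phi$ exists. Extended by the identity on $W$, it is locally quasiconformal across the Lipschitz curve $\Gamma$. So it preserves traces on $\Gamma$, as well as energies. Deleting $E_j$ does not change the class of functions of finite energy. Hence the data agree.

Conversely, suppose that the data agree. Then both media give the same $D$ and $\delta$, and $\iota_1=\iota_2$ on $W\cup\Gamma$. Put
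\begin{equation}\label{phi}
E_1=\iota_1^{-1}\big(D\setminus\iota_2(\hD_2)\big),\quad E_2=\iota_2^{-1}\big(D\setminus\iota_1(\hD_1)\big),\quad\Phi=\iota_2^{-1}\circ\iota_1 .
\end{equation}
The set $E_j$ is contained in $\hO_j$, is closed in $\hD_j$, and is removable by Proposition \ref{remov}. The map $\Phi$ has the required properties, since both $\iota_j$ carry $\hs_j$ to the conductivity of $D$.
\end{proof}

\subsection{Grounded data}
We reduce this case to the previous one by the classical ground state substitution. It produces a conductivity which degenerates at the boundary even if $\hs$ is constant, so the absence of bounds in the preceding sections is needed here.

\begin{proof}[Proof of Theorem \ref{teo2} for grounded data]
The condition is sufficient, as before: a compactly supported $H^1$ function can be approximated by functions which vanish near a given closed set of zero capacity, without changing it near $\Gamma$.

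For the converse, consider first one of the two media, with $D_n$ as in Lemma \ref{approx}. Let $h_n$ equal $1$ for $|z|\ge1/2$, vanish outside $D_n$, and solve the Dirichlet problem for $\hs$ in $D_n\cap\{|z|<1/2\}$. By the maximum principle and Harnack's inequality, $h_n$ increases to a continuous function $h$ with $0<h\le1$ on $\hD$. It satisfies $-\nabla\cdot\hs\nabla h=\kappa$, where $\kappa$ is a measure with smooth density on $|z|=1/2$. The energy of $h_n$ equals its flux through this circle, so it tends to $\int d\kappa$.

Let $\mathcal K$ be the space of $H^1$ functions on $\hD\cap\D$ which vanish outside a compact subset of $\hD$. Since $\nabla h\in L^p$ locally for some $p>2$, multiplication by $h$ is a bijection of $\mathcal K$. Testing the equation of $h$ with $hv^2$ gives
\begin{equation}\label{ground}
\int h^2\hs\nabla v\cdot\nabla v=\int\hs\nabla u\cdot\nabla u-\int u^2\,d\kappa,\qquad u=hv\in\mathcal K .
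\end{equation}

The conductivity $h^2\hs$ is locally elliptic in $\hD$ and satisfies (\ref{norm}). By (\ref{ground}), the functions $v_n=h_n/h\in\mathcal K$, which increase to $1$, have $h^2\hs$-energy tending to zero. So $vv_n\to v$ in this energy for every bounded $v$ of finite energy. For smooth $g$ the minimizer $u_g$ of $h^2\hs$ is bounded, and it is therefore the limit of any sequence which minimizes (\ref{ground}) in $\mathcal K$ with trace $g$.

The $h_n$ form a minimizing sequence for the $\hs$-energy among the functions of $\mathcal K$ equal to $1$ for $|z|\ge1/2$. As in (\ref{glue}), the integral over $\hO$ in this problem can be replaced by $Q^0_{\hs}(u|_\Gamma)$. So $Q^0_{\hs}$ determines $h|_W$ and $\kappa$. The same replacement on the right side of (\ref{ground}) shows that $Q^0_{\hs}$ determines the operator $\Lambda$ of $h^2\hs$ and the restrictions to $W$ of its minimizers.

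Now let $Q^0_{\hs_1}=Q^0_{\hs_2}$, and let $h^{(1)},h^{(2)}$ be the two functions $h$. Apply the preceding sections to the conductivities $(h^{(j)})^2\hs_j$. They give the same $D$ and $\delta$, and $\iota_1=\iota_2$ on $W\cup\Gamma$. So (\ref{phi}) defines a map $\Phi$ which carries one of these conductivities to the other.

The set $D\setminus\iota_j(\hD_j)$ has zero area by Proposition \ref{remov}. Transport $v_n$ to $D$ and extend it by zero. For a cut-off function $\varphi$ in a chart, $\varphi(1-v_n)$ equals $\varphi$ near this set and tends to zero in $H^1$. So the set has zero capacity, and the same holds for $E_1$ and $E_2$.

Finally, $1/h^{(1)}$ and $(1/h^{(2)})\circ\Phi$ both solve the conductivity equation of $(h^{(1)})^2\hs_1$ in the connected open set $(\hD_1\cap\{|z|<1/2\})\setminus E_1$. They agree for $1/4<|z|<1/2$. Since solutions are locally real parts of quasiregular maps, they agree everywhere. Hence $\Phi_*\hs_1=\hs_2$.
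\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (a), the map $\Phi$ of (\ref{phi}) is conformal on the connected set $\hD_1\setminus E_1$ and is the identity on $W$. So it is the identity.

In (b), sufficiency is part of Theorem \ref{teo2}. Conversely, let $F$ and $F_0$ be the maps of Theorem \ref{teo1} for $(\hO,\hs)$ and for $(\D,I)$. They take values in the same $\Omega$ and agree on $W\cup\Gamma$. By the last assertion of that theorem, $F_0$ is onto. So we can take $\Phi=F^{-1}\circ F_0$.
\end{proof}

\end{document}
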